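\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sinf}{\mathbb{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}

\newtheorem{introthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\title{On the modulus of continuity of center foliations and leaf conjugacies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\maketitle

\begin{abstract}
We show that the center, center-stable and center-unstable foliations of a smooth partially hyperbolic diffeomorphism need not have H\"older holonomy, and that the leaf conjugacy of Hirsch, Pugh and Shub need not be H\"older. This settles two problems left open by Pugh, Shub and Wilkinson. The first phenomenon occurs on a $C^1$-open set in dimension four, and in dimension five no iterated logarithm is a modulus of continuity for all the holonomies. The second one occurs in dimension three.
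\end{abstract}

\bigskip

\centerline{AMS Subject Classification: 37D30, 37D10, 37C15.}

\bigskip

Let $g$ be a $C^1$ diffeomorphism of a closed Riemannian manifold $M$. It is {\em partially hyperbolic} if there is a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ such that some iterate of $Dg$ contracts $E^s$, expands $E^u$, and at each point stretches the vectors of $E^c$ more than those of $E^s$ and less than those of $E^u$. It is {\em dynamically coherent} if $E^{cs}=E^c\oplus E^s$ and $E^{cu}=E^c\oplus E^u$ are tangent to invariant foliations $\W^{cs}$ and $\W^{cu}$. These intersect in the {\em center foliation} $\W^c$. One then calls $g$ {\em plaque expansive} if, for some $\delta>0$, any two bi-infinite $\delta$-pseudo-orbits which jump only within center plaques, and which stay $\delta$-close to each other, lie at every time in a common center plaque.

By a theorem of Hirsch, Pugh and Shub \cite[Theorem 7.1]{hps77}, a plaque expansive center foliation is structurally stable. Every $g'$ which is $C^1$-close to $g$ has an invariant center foliation, and there is a homeomorphism $h$, $C^0$-close to the identity, which maps center leaves of $g$ onto center leaves of $g'$ and satisfies $h(g(L))=g'(h(L))$ for every leaf $L$. It is called the {\em leaf conjugacy}.

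When $E^c=0$, the conjugacy and the holonomies of the invariant foliations are H\"older continuous (see \cite{ano67,ss92}). For every partially hyperbolic diffeomorphism of class $C^2$, the three bundles and the holonomies of the strong foliations are H\"older \cite{psw97}. Pugh, Shub and Wilkinson \cite{psw12} studied the two remaining questions. Are the holonomies of $\W^c$, $\W^{cs}$ and $\W^{cu}$ H\"older? Can the leaf conjugacy be chosen H\"older? They proved that both answers are positive for perturbations of a diffeomorphism whose bundles $E^{cs}$ and $E^{cu}$ are $C^1$, and also when the center leaves are compact with bounded volume. Skew products had been treated by Ni\c{t}ic\u{a} and T\"or\"ok \cite{nt98} and by Ilyashenko and Negut \cite{in12}. Results of this kind are used in rigidity theory, see for instance \cite{wan26}. The general case is left open in \cite[Sections 1 and 4]{psw12}. A H\"older distribution may be tangent to a foliation which is not H\"older \cite{wil98}, but to our knowledge no dynamical counterexample to either question was known.

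Our first aim is to show that the holonomies can robustly fail to be H\"older. Let $\log^{(n)}$ be the $n$-th iterate of the logarithm. We say that a map $h$ {\em has modulus $\mu_n$} if $d(h(x),h(y))\leq C\mu_n(d(x,y))$ for some $C$ and all nearby $x,y$, where
\[
\mu_n(t)=1/\log^{(n)}(1/t).
\]
A germ is H\"older, or has modulus $\mu_n$, if one of its representatives does. The constants and the exponent may depend on the germ.

\begin{introthm}
\label{hol}
In each of the dimensions $4$ and $5$ there are a closed manifold $M$ and a non-empty open set $\mathcal{U}\subset\mathrm{Diff}^1(M)$ of partially hyperbolic, dynamically coherent and plaque expansive diffeomorphisms, such that for every $g\in\mathcal{U}$ each of the foliations $\W^c$, $\W^{cs}$, $\W^{cu}$ has:
\begin{enumerate}
\item in dimension $4$, a holonomy germ which is not H\"older;
\item in dimension $5$, for every $n\geq1$, a holonomy germ which does not have modulus $\mu_n$.
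\end{enumerate}
\end{introthm}

Smoothness does not help, since $\mathcal{U}$ contains $C^\infty$ maps. Nor does bunching: the rates of expansion and contraction along $E^c$ can be taken arbitrarily close to $1$, while those along $E^u$ and $E^s$ are close to $e$ and $1/e$.

Our second result concerns the leaf conjugacy, and holds in the lowest possible dimension.

\begin{introthm}
\label{conj}
On a closed $3$-manifold there is a smooth family $P_\eps$, $0<\eps\leq\eps_0$, of partially hyperbolic, dynamically coherent and plaque expansive $C^\infty$ diffeomorphisms, each with a unique center foliation, and there is $r_0>0$ with the following property. If $\eps'<\eps$ and $h$ is a homeomorphism, $r_0$-close to the identity, which maps center leaves of $P_\eps$ onto center leaves of $P_{\eps'}$, then $h$ is not H\"older on any non-empty open set.
\end{introthm}

Thus every $P_\eps$ has arbitrarily $C^\infty$-small perturbations for which no choice of the leaf conjugacy is H\"older. The centers in Theorem \ref{hol} have dimension $2$ and $3$. We do not know whether one-dimensional center foliations always have H\"older holonomy.

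In one lemma we use the approach of Abbondandolo and Majer \cite{am06} to the stable manifold theorem, which is related to that of Irwin \cite{irw70}. They view the orbits converging to a hyperbolic fixed point as the zero set of a map on a space of sequences, whose differential has a convolution operator as right inverse. This set is as regular as the data, and the possible bad behavior of the stable manifold is due to the evaluation at time zero. We apply their argument to the geodesic rays of a family of hyperbolic metrics $\sigma_\theta$ on a surface. It shows that the direction towards a point $b$ at infinity depends on $\theta$ in a Lipschitz way, uniformly in $b$ (Lemma \ref{angle}). Consequently, if we follow the geodesic flow while $\theta$ changes slowly, each $b$ has a well-behaved set of orbits heading to it, and their initial points form a center-stable leaf. The distance between two leaves is exponentially small in the time an orbit needs to tell their points at infinity apart.

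Let us sketch how this time is made long in dimension $5$. The surface has two handles, and the parameter $\theta_j$ stretches the $j$-th handle exponentially. While an orbit crosses one handle, we let the parameter of the other one grow and we lock the parameter of the handle being crossed. Thanks to the lock, every crossing ends, and so distinct leaves are disjoint. But each crossing lasts an exponential of the duration of the previous one. Two leaves which are far apart after $k$ handles therefore start at a distance whose inverse is a tower of exponentials of height comparable to $k$.

The idea of combining geodesic flows with mapping classes is due to Bonatti, Gogolev and Potrie \cite{bgp16} and to Bonatti, Gogolev, Hammerlindl and Potrie \cite{bghp20}, who credit Flaminio with the use of paths of hyperbolic metrics; see also \cite{fg16} for bundles with fiberwise hyperbolic dynamics. The maps $P_\eps$ are variants of the examples in \cite{bgp16}. In the pseudo-Anosov examples of \cite{bghp20} the center leaves merge, and this is what our locks are designed to prevent.

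\section{Notation and preliminary facts}
\label{prel}

\paragraph{Conventions.}
Foliations have $C^1$ leaves, tangent to a continuous distribution, and holonomies are taken between smooth transverse discs. Logarithms are in base $2$, and $\log^* t$ is the least $n$ with $\log^{(n)}t\leq1$. The letter $C$ denotes positive constants, whose value may change.

\paragraph{Twisting a hyperbolic metric.}
Let $c$ be a simple closed geodesic of length $\ell$ on an oriented hyperbolic surface $(S,\sigma)$. On a collar of $c$ we have Fermi coordinates $(r,s)\in[-2\rho,2\rho]\times\R/\ell\Z$, with $\sigma=dr^2+\cosh^2r\,ds^2$. Let $\kappa(r)$ be smooth, equal to $0$ near $-2\rho$ and to $1$ for $r\geq-3\rho/2$. The Fenchel--Nielsen twist of $\sigma$ is the metric
\begin{equation}
\label{twist}
dr^2+\cosh^2 r\,\bigl(ds+t\ell\kappa'(r)\,dr\bigr)^2,\qquad t\in\R,
\end{equation}
extended by $\sigma$ outside the collar. It is hyperbolic, as the substitution $s\mapsto s+t\ell\kappa(r)$ shows. Raising $t$ by one amounts to pulling it back by the Dehn twist $(r,s)\mapsto(r,s+\ell\kappa(r))$, whose handedness depends on the orientation chosen for $s$.

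From now on $S$ is closed of genus three. Let $S_1,S_2\subset S$ be disjoint one-holed tori with geodesic boundaries $c_1,c_2$, and let $S_0$ be the closure of their complement. Let $c_0$ and $c'$ be simple closed geodesics in the interior of $S_0$ which meet exactly once. We reserve the letter $\ell$ for the length of $c_0$.

For $j=1,2$, take two simple closed geodesics in $S_j$ meeting once, and Dehn twists $\varphi',\varphi''$ of opposite handedness about them, supported in the interior of $S_j$. Then $\varphi_j=\varphi''\circ\varphi'$ acts on $H_1(S_j)=\Z^2$ by a matrix $A_j$ with eigenvalues $\lambda^{\pm1}$, where $\lambda=(3+\sqrt5)/2>2$. The first twist joins $\sigma$ to $\varphi'^*\sigma$, and the pull-back by $\varphi'$ of the second one joins $\varphi'^*\sigma$ to $\varphi_j^*\sigma$. Making these paths stationary near their ends, we obtain a smooth family of hyperbolic metrics $\sigma^j_t$, $t\in\R$, with
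\[
\sigma^j_0=\sigma,\qquad \sigma^j_{t+1}=\varphi_j^*\sigma^j_t,
\]
which agree with $\sigma$ outside a compact subset of the interior of $S_j$.

Fix $\rho>0$ so small that the $2\rho$-collars of $c_0,c_1,c_2$ are embedded, pairwise disjoint, and disjoint from the supports of these two families and of $\varphi_1,\varphi_2$. Let $\sigma^0_t$ be the twist (\ref{twist}) about $c_0$, with Dehn twist $\varphi_0$. The three deformations have disjoint supports, so they combine into a family of hyperbolic metrics $\sigma(t_0,t_1,t_2)$.

\paragraph{Three models.}
We use the following families $\sigma_\theta$, $\theta\in\R^m$, writing $\theta=\theta_1$ when $m=1$:
\[
\text{(A)}\ \ \sigma_\theta=\sigma(\theta,0,0),\qquad
\text{(B)}\ \ \sigma_\theta=\sigma(\theta,\theta,0),\qquad
\text{(C)}\ \ \sigma_\theta=\sigma(0,\theta_1,\theta_2).
\]
Model (A) gives Theorem \ref{conj}, while (B) and (C) give the two parts of Theorem \ref{hol}.

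Let $\tS$ be the universal cover of $S$, with deck group $\Gamma$. Let $\tM$ be the manifold of triples $p=(z,\xi,\theta)$, where $z\in\tS$, $\xi$ is an oriented direction at $z$, and $\theta\in\R^m$. The level sets of $\theta$ are called {\em fibers}. Raising $\theta_j$ by one pulls $\sigma_\theta$ back by a diffeomorphism, namely $\varphi_0$, $\varphi_0\varphi_1$ or $\varphi_j$. Consider the maps which raise $\theta_j$ by one and move $(z,\xi)$ by a lift of the inverse of this diffeomorphism. Together with $\Gamma$ they generate a group acting freely and properly on $\tM$. The quotient $M$ is a closed manifold of dimension $3+m$, which fibers over $\R^m/\Z^m$.

Each fiber is the unit tangent bundle of a hyperbolic metric. Let $X$, $U$, $V$ generate the geodesic flow and the unstable and stable horocycle flows of the fibers, and set $Y_j=\partial/\partial\theta_j$. These vector fields descend to $M$, and we declare them orthonormal. The orbits of $U$ will be called {\em horocycles}.

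Let $\chi_j:S\to[0,1]$ be smooth, equal to $1$ on the $\rho$-neighborhood of $S_j$ and to $0$ outside its $2\rho$-neighborhood. In model (A) take instead $\chi_1=0$. The vector field
\[
Z_\eps=X+\eps\sum_{j=1}^m\bigl(1-\chi_j(z)+\chi_j(z)\cos2\pi\theta_j\bigr)Y_j
\]
descends to $M$, because each $\chi_j$ is invariant under every $\varphi_i$. Its flow is denoted by $\Phi_\eps^t$.

\begin{rem}
\label{rev}
The map $(z,\xi,\theta)\mapsto(z,-\xi,-\theta)$ carries $-Z_\eps$ to the vector field $Z_\eps$ of the family $\sigma_{-\theta}$. This family has all the properties listed above, with $\varphi_j^{-1}$ in place of $\varphi_j$. We choose all constants so that they serve both families. Then every statement about positive times has a counterpart for negative times.
\end{rem}

\paragraph{Angles.}
The metrics $\sigma_\theta$ on $\tS$ are bi-Lipschitz equivalent, so they have the same circle at infinity $\Sinf$. For $p=(z,\xi,\theta)$ and $b\in\Sinf$, let $\angle(p,b)\in\R/2\pi\Z$ be the $\sigma_\theta$-angle between $\xi$ and the $\sigma_\theta$-ray from $z$ to $b$. We take $|\angle|\in[0,\pi]$, and we set $w=\tan(\angle/2)\in\R\cup\{\infty\}$. With the usual normalization of $U$ and $V$, and for fixed $b$,
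\begin{equation}
\label{ric}
Xw=w,\qquad Uw=1,\qquad Vw=-w^2,\qquad X\angle=\sin\angle .
\end{equation}
Derivatives in $\theta$ are controlled by the next lemma. It is a form of the smooth dependence on parameters in structural stability (see \cite{lmm86}), and we prove it by the method of \cite{am06}.

\begin{lem}
\label{angle}
The function $\angle(\cdot,b)$ is smooth. Both $\angle$ and its differential in $p$ are continuous in $(p,b)$, and this differential is bounded by a constant $K\geq1$.
\end{lem}

\begin{proof}
Identify $G=PSL(2,\R)$ with the directions of the upper half-plane, the identity being the direction from $i$ to $0$. Let $Q_\theta$ be the orientation preserving isometry from $(\tS,\sigma_\theta)$ to the half-plane which sends a fixed direction to the identity. It induces a smooth map $x:\tM\to G$, homomorphisms $R_\theta:\Gamma\to G$ depending smoothly on $\theta$, and homeomorphisms $h_\theta:\Sinf\to\R\cup\{\infty\}$. With a suitable sign convention for angles, $w(p,b)=x(p)^{-1}(h_\theta(b))$.

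Fix $\theta_0$ and $b$. Let $x_n\in G$ be the direction at time $n\in\N$ of the ray from $i$ to $h_{\theta_0}(b)$, so that $x_{n+1}^{-1}x_n$ is the multiplication by $e$. Write $x_n=R_{\theta_0}(\gamma_n)k_n$, with $\gamma_0=1$ and $k_n$ in a compact set independent of $b$. The elements $\gamma_{n+1}^{-1}\gamma_n$ then belong to a finite set independent of $b$. Put $x_n(\theta)=R_\theta(\gamma_n)k_n$ and $B_n(\theta)=x_{n+1}(\theta)^{-1}x_n(\theta)$, and define
\[
F(\theta,u)(n)=u(n+1)-B_n(\theta)(u(n)),\qquad u\in\ell_\infty(\N,\R).
\]
The map $F$, with values in $\ell_\infty(\N,\R)$, is smooth on a neighborhood of $(\theta_0,0)$, and neither this neighborhood nor the bounds on the derivatives depend on $b$. We have $F(\theta_0,0)=0$. The operator $D_uF(\theta_0,0)$ is the shift minus $e$ times the identity, and its inverse is the convolution
\[
y\longmapsto\Bigl(-\sum_{j\geq0}e^{-j-1}y(n+j)\Bigr)_{n\in\N}.
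\]
By the implicit function theorem, the zeros of $F$ near $(\theta_0,0)$ form a smooth family $u_\theta$ with $\|u_\theta\|_\infty\leq1/2$. Its domain and the bounds on its first two derivatives do not depend on $b$.

The point $\zeta=x_n(\theta)(u_\theta(n))$ is independent of $n$, and we claim that $\zeta=h_\theta(b)$. The base points of $x_n(\theta)$ converge to $h_\theta(b)$, so any two other points at infinity are seen from them under an angle tending to zero. Choose $\zeta'\neq h_\theta(b)$ with $|x_0^{-1}(\zeta')|\geq1$. For $\theta$ near $\theta_0$ every $B_n(\theta)$ maps $\{|w|\geq1\}$ into itself, so $|x_n(\theta)^{-1}(\zeta')|\geq1$ for all $n$. As $|u_\theta(n)|\leq1/2$, the angle between $\zeta$ and $\zeta'$ does not tend to zero, and the claim follows.

Hence $h_\theta(b)=x_0(u_\theta(0))$ is smooth in $\theta$, with first and second derivatives bounded locally in $\theta$ and uniformly in $b$. Since each $h_\theta$ is continuous, $h_\theta(b)$ is jointly continuous. So is its derivative in $\theta$, being a locally uniform limit of difference quotients. Finally, $\angle$ is invariant under the action of the deck group on $\tM\times\Sinf$, and $M$ is compact. This gives $K$.
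\end{proof}

\paragraph{Walls and tiles.}
A {\em wall} is a lift of $c_0$, $c_1$ or $c_2$ to $\tS$. Walls are geodesics for every $\sigma_\theta$, and in the collar of a wall the $\sigma_\theta$-distance to it is $|r|$. A {\em half-plane} $H$ is the closure of a side of a wall $\partial H$, and $H(\infty)\subset\Sinf$ is its closed arc at infinity. Every open arc of $\Sinf$ contains some $H(\infty)$. A {\em tile} is the closure of a component of the complement of the walls.

We denote by $H^+$ and $T^+$ the closed $\rho$-neighborhoods of a half-plane and of a tile. They do not depend on $\theta$, and they are convex for every $\sigma_\theta$. The set $T^+$ is the intersection of the sets $H^+$, where $H\supset T$ is bounded by a wall of $T$. Recall that from a point at distance $D$ from $H$, the arc $H(\infty)$ is seen as the set of directions within
\[
\Pi(D)=\arccos\tanh D
\]
of the perpendicular dropped to $H$.

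\section{Slow paths and their targets}
\label{slow}

\paragraph{Slow paths.}
Fix $0<\eta<1/10$ with $\eta<\Pi(\rho)$ and $\Pi(\rho)+3\eta<\pi/2$. A piecewise $C^1$ path $p(t)=(z(t),\xi(t),\theta(t))$ in $\tM$ is {\em slow} if $|p'-X(p)|\leq\alpha$. Here $\alpha>0$ is so small that $2K\alpha\leq\sin\eta$ and that, in the metric $\sigma_{\theta(t)}$, the velocity $z'(t)$ of a slow path has length in $[1/2,2]$ and makes an angle at most $\eta$ with $\xi(t)$. Unless otherwise stated, paths are defined for $t\geq0$.

By (\ref{ric}) and Lemma \ref{angle}, along a slow path the function $|\angle(p(t),b)|$ increases at rate at least $\frac12\sin\eta$ whenever its value is in $[\eta,\pi-\eta]$. So for each $b\in\Sinf$,
\begin{equation}
\label{dich}
\text{either }|\angle(p(t),b)|<\eta\text{ for all }t,\quad\text{or }|\angle(p(t),b)|>\pi-\eta\text{ for all large }t.
\end{equation}
In the first case we call $b$ a {\em target} of the path.

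\begin{lem}
\label{bounded}
The targets of a slow path form a non-empty closed arc, possibly reduced to a point. If $\theta(t)$ is bounded, there is exactly one target.
\end{lem}

\begin{proof}
The set of targets is the intersection of the decreasing arcs $\{b\mid|\angle(p(t),b)|\leq\pi/2\}$, whence the first claim.

The path has no accumulation point as $t\to\infty$, because at such a point some $b$ would have angle $\pi/2$, against (\ref{dich}). So if $\theta(t)$ is bounded, there are $t_i\to\infty$ with $\theta(t_i)\to\theta_\infty$ and $z(t_i)\to\zeta\in\Sinf$. Any two points of $\Sinf\setminus\{\zeta\}$ are seen from $z(t_i)$ under an angle tending to zero. This holds for $\sigma_{\theta_\infty}$, hence for $\sigma_{\theta(t_i)}$ by Lemma \ref{angle}. Some point of $\Sinf\setminus\{\zeta\}$ is not a target, so by (\ref{dich}) none of them is.
\end{proof}

\begin{lem}
\label{walls}
Let $H$ be a half-plane such that $H(\infty)$ contains a target of a slow path.
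\begin{enumerate}
\item If $z(t)$ is at distance at least $\rho$ from $H$, then $\xi(t)$ is within $\Pi(\rho)+\eta$ of the perpendicular dropped to $H$. Once $z(t)$ is in $H^+$, it stays there.
\item If $z(t)$ is never in $H^+$, then all the points of $H(\infty)$ are targets.
\item Let $T$ be the tile adjacent to $\partial H$ and not contained in $H$. If $z(t_0)\in T^+$, $t\geq t_0$ and $z(t)\notin H$, then $z(t)\in T^+$.
\end{enumerate}
\end{lem}

\begin{proof}
The direction to the target is within $\Pi(\rho)$ of the perpendicular, which gives the first claim. On $\partial H^+$ the velocity $z'$ is then within $\Pi(\rho)+2\eta<\pi/2$ of the inner normal, and (i) follows. In (ii), every $b\in H(\infty)$ satisfies $|\angle(p(t),b)|\leq2\Pi(\rho)+\eta<\pi-\eta$ for all $t$, and we apply (\ref{dich}). For (iii), consider the half-planes containing $T$ and bounded by its walls. One of them contains the complement of $H$. All the others contain $H$, so (i) applies to them.
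\end{proof}

\paragraph{Admissible paths.}
A piecewise $C^1$ path is {\em admissible} if $|p'-Z_\eps(p)|\leq\eps/2$. Along it $|\theta_j'|\leq2\eps$. Moreover $\theta_j'\geq\eps/2$ if $\chi_j(z)=0$ or $\theta_j\in\Z$, while $\theta_j'\leq-\eps/2$ if $\chi_j(z)=1$ and $\theta_j\in\Z+\frac12$. Therefore:
\begin{itemize}
\item[(L1)] the integer part $\lfloor\theta_j(t)\rfloor$ never decreases;
\item[(L2)] on a time interval where $\chi_j(z(t))=1$, the coordinate $\theta_j$ stays in $[n,n+\frac32]$, where $n$ is its initial integer part.
\end{itemize}

Given a tile $T$, we define the {\em straightening} $p\mapsto\hat p=(\hat z,\hat\xi,\hat\theta)$ of the points with $z\in T^+$. If $T$ lies over $S_j$ with $j=1,2$, then $\sigma_\theta|_{T^+}$ depends either on $\theta_j$ alone or on no coordinate. We keep $z$ and $\xi$, and we set to zero the coordinates on which it does not depend. If $T$ lies over $S_0$, let $t_0$ be the twist parameter of $\sigma_\theta$. Let $\iota_\theta:T^+\to T^+$ be given by
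\begin{equation}
\label{iota}
(r,s)\longmapsto(r,s+t_0\ell\kappa(r))
\end{equation}
near those walls of $T$ over $c_0$ for which $T$ is on the side $r<0$, and by the identity elsewhere. It is an isometry from $\sigma_\theta$ to $\sigma$, and it preserves each wall of $T$. We move $(z,\xi)$ by $\iota_\theta$ and we set $\hat\theta=0$.

In both cases the straightening preserves $X$, $U$, $V$ and sends each $Y_j$ to a bounded vector field. Since $T^+$ is convex, it also preserves the distances to the walls of $T$ and the angles to their endpoints. From now on $0<\eps\leq\eps_0$, with $\eps_0$ so small that admissible paths and their straightenings are slow.

\begin{prop}
\label{one}
An admissible path has exactly one target.
\end{prop}

\begin{proof}
Otherwise, by Lemma \ref{bounded}, there is a half-plane $H$ such that $H(\infty)$ consists of targets. This arc is always seen under an angle less than $2\eta<2\Pi(\rho)$, so $z(t)$ is never in $H^+$. Let $H_1\supset\dots\supset H_n=H$ be the half-planes which contain $H$ and do not contain $z(0)$. Let $i$ be the least index such that $z(t)$ is never in $H_i^+$, and let $T$ be the tile adjacent to $\partial H_i$ and not contained in $H_i$.

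If $i=1$, then $z(0)\in T$. If $i>1$, then at some time $z(t)$ is within distance $\rho$ of $\partial H_{i-1}$, which is a wall of $T$. In both cases Lemma \ref{walls} (iii) shows that $z(t)\in T^+$ for all large $t$. By Lemma \ref{walls} (ii), both endpoints of $\partial H_i$ are targets. They are then targets of the straightened path as well. But along that path $\hat\theta$ is bounded, by (L2). This contradicts Lemma \ref{bounded}.
\end{proof}

If the target of an admissible path is in $H(\infty)$, we denote by $\tau(H)$ the first time at which $z(t)\in H^+$. It is finite, by Lemma \ref{walls} (ii) and Proposition \ref{one}.

\section{The invariant foliations}
\label{fol}

\paragraph{The open set $\mathcal{U}$.}
Let $f$ be the time-one map of $X$. At $p\in\tM$, let $\nu^+$ be the differential of $w(\cdot,b)$ and $\nu^-$ that of $1/w(\cdot,a)$, where $b$ and $a$ are the forward and backward endpoints of the geodesic through $p$. By Lemma \ref{angle} these are continuous $1$-forms on $M$, and by (\ref{ric}) they satisfy $f^*\nu^\pm=e^{\pm1}\nu^\pm$. Their common kernel $E^c_f$ is an invariant complement of $\R U\oplus\R V$, and $d\theta$ maps it onto $\R^m$ with kernel $\R X$. Since $Df$ preserves $X$ and $d\theta$, the norm of $Df^n$ on $E^c_f$ is $O(1+|n|)$. As $Df\,U=eU$ and $Df\,V=e^{-1}V$, the map $f$ is partially hyperbolic.

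Using a norm on $E^{cs}_f$ for which $\|Df\|\leq2$, we get arbitrarily thin cone fields around $\R U$ which $Df$ maps strictly into themselves. Fix one of them, $\mathcal{C}$, so thin that $Df$ expands its vectors by more than $2$ and that
\begin{equation}
\label{cone}
|dw(\cdot,b)[v]|\geq|v|/2\qquad\text{for $v\in\mathcal{C}$, at points where }|w(\cdot,b)|\leq3 .
\end{equation}
This is possible by (\ref{ric}) and Lemma \ref{angle}. A map near $f$ is always lifted to $\tM$ near the time-one map of $X$. Let $\mathcal{N}$ be a $C^1$-open neighborhood of $f$ such that, for $g\in\mathcal{N}$:
\begin{itemize}
\item $g$ is partially hyperbolic, $E^u$ is inside $\mathcal{C}$, $E^{cs}$ is transverse to $\mathcal{C}$, and $Dg$ preserves $\mathcal{C}$ and expands its vectors by at least $2$;
\item $E^c$ is transverse to $\R U\oplus\R V$, and $E^c\cap\ker d\theta$ is spanned by a vector field $X+a_1U+a_2V$ whose integral curves are slow;
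\item $|w(g(p),b)-e\,w(p,b)|\leq1/10$ whenever $|w(p,b)|\leq1$.
\end{itemize}
We also require the time-reversed conditions, and we decrease $\eps_0$ so that $\Phi^1_\eps\in\mathcal{N}$.

Now fix $\eps$. There is $\delta_0>0$ such that every $2\delta_0$-pseudo-orbit $(p_n)$ of $\Phi^1_\eps$ is interpolated by an admissible path. Indeed, set $p(n+t)=\Phi^t_\eps(y_n(t))$ for $t\in[0,1]$, where $y_n$ is the short geodesic from $p_n$ to $\Phi_\eps^{-1}(p_{n+1})$. We let $\mathcal{U}$ be the set of those $g\in\mathcal{N}$ such that $g^{\pm1}$ is at $C^0$-distance less than $\delta_0$ from $\Phi_\eps^{\pm1}$.

\paragraph{Leaves as stable sets.}
Let $g\in\mathcal{U}$. By Proposition \ref{one}, the interpolated orbit of $p\in\tM$ has a single target $\beta(p)$. Set
\[
N(p,b)=\inf\{n\geq0\mid|w(g^n(p),b)|>1\},\qquad L(b)=\{p\in\tM\mid N(p,b)=\infty\}.
\]
By (\ref{dich}), $L(b)=\beta^{-1}(b)$, this set is $g$-invariant, and $|\angle(\cdot,b)|<\eta$ on it. The map $\beta$ has a closed graph, so it is continuous.

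\begin{prop}
\label{leaves}
Every $g\in\mathcal{U}$ is dynamically coherent and plaque expansive, and the sets $L(b)$ are the leaves of the lift of $\W^{cs}$. Each horocycle on which $w(\cdot,b)$ is finite meets $L(b)$ exactly once. If $N=N(p,b)$ is positive and finite, and $q$ is the point of $L(b)$ on the horocycle of $p$, then
\begin{equation}
\label{sep}
C^{-N}\leq\dist(p,L(b))\leq d(p,q)\leq8\cdot2^{-N}.
\end{equation}
\end{prop}

\begin{proof}
Write $w=w(\cdot,b)$. Let $J\subset\{|w|\leq1\}$ be a compact arc tangent to $\mathcal{C}$. Then $g(J)$ is tangent to $\mathcal{C}$ and lies in $\{|w|\leq3\}$, so $w$ is monotone on it by (\ref{cone}). By induction, $J_n=\{p\in J\mid N(p,b)>n\}$ is connected and $g^n(J_n)$ has length at most $4$. Thus $J_n$ has length at most $4\cdot2^{-n}$, and $J$ meets $L(b)$ at most once. If $w(J)=[-1,1]$, then $w(g^n(J_n))=[-1,1]$ for every $n$, so $J$ does meet $L(b)$. On a horocycle, $w$ is either identically infinite or an arclength parameter. This proves the claim on horocycles and the upper bound in (\ref{sep}). For the lower bound, $|\angle(g^N(p),b)|>\pi/2$, so $g^N(p)$ is at distance at least $1/K$ from $L(b)$, and $g$ is Lipschitz.

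It follows that the closed set $L(b)$ is the graph, along the flow of $U$, of a bounded function on the connected hypersurface $\{w=0\}$. This function is therefore continuous. Let $p_i\neq q_i$ be points of $L(b)$ converging to $p$, and assume that the directions of the segments $p_iq_i$ converge to a vector $v\notin E^{cs}$. Some $Dg^n(p)v$ is in the interior of $\mathcal{C}$. For large $i$, the short geodesic from $g^n(p_i)$ to $g^n(q_i)$ is then tangent to $\mathcal{C}$, lies in $\{|w|\leq1\}$, and meets $L(b)$ twice, which is impossible. So all limits of secants lie in $E^{cs}$, and $L(b)$ is a $C^1$ hypersurface tangent to $E^{cs}$.

Given $p$, let $y$ vary in a small disc through $p$ transverse to $U$, and let $q$ vary in a short arc of the horocycle of $p$. Send $(y,q)$ to the point of $L(\beta(q))$ on the horocycle of $y$. This map is continuous and injective, so by invariance of domain it is a foliation box. In it, distinct plaques have distinct values of $\beta$. The resulting foliation is invariant under $g$ and under deck transformations, and it defines $\W^{cs}$. Remark \ref{rev} gives $\W^{cu}$.

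Finally, take two $\delta$-pseudo-orbits which jump within center plaques and stay $\delta$-close, and lift them to sequences $(p_n)$, $(q_n)$ with the same properties. Then $\beta(p_n)=b$ and $\beta(q_n)=b'$ do not depend on $n$. If $\delta$ is small, $(p_n)$ is interpolated by an admissible path, and $|\angle(p_n,b')|\leq\eta+K\delta<\pi/2$. So $b$ and $b'$ are both targets of this path, and $b=b'$ by Proposition \ref{one}. Hence $p_n$ and $q_n$ lie in a common local leaf of $\W^{cs}$. By Remark \ref{rev} the same holds for $\W^{cu}$, so they lie in a common center plaque.
\end{proof}

The exit time $N$ can be read off from the walls. Say that a half-plane $H'$ is {\em deep in} $H$ if $H'\subset H$ and at least $k_0$ walls separate $\partial H'$ from $\partial H$. These two walls are then at distance at least $4\rho k_0$ for every $\sigma_\theta$. We fix $k_0$ so that $2\Pi(4\rho k_0-\rho)<\eta$.

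\begin{lem}
\label{exit}
Let $H'$ be deep in $H$, let $\beta(p)\in H'(\infty)$, and compute $\tau$ along the interpolated orbit of $p$.
\begin{enumerate}
\item If $b\in H'(\infty)$, then $N(p,b)\geq\tau(H)$.
\item If neither $b$ nor the backward endpoint $a$ of the geodesic through $p$ is in the interior of $H(\infty)$, then $N(p,b)\leq\tau(H')+1$.
\end{enumerate}
\end{lem}

\begin{proof}
For $t<\tau(H)$, the arc $H'(\infty)$ is seen under an angle less than $\eta$, and it contains the target. So in case (i) we have $|\angle(p(t),b)|<2\eta$. For $t\geq\tau(H')$, the complement of $H(\infty)$ is seen under an angle less than $\eta$. Since $|\angle(p(t),a)|>\pi-\eta$ for all $t\geq0$, in case (ii) we get $|\angle(p(t),b)|>\pi-2\eta$.
\end{proof}

\section{The time needed to cross a tile}
\label{cross}

A {\em crossing} of a tile $T$ is a pair of half-planes $(H,H')$, bounded by distinct walls of $T$, with $T\subset H$ and $T\not\subset H'$. Then $H'\subset H$. Consider an admissible path with $z(0)\notin H^+$ and with target in $H'(\infty)$. By Lemma \ref{walls} (iii),
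\begin{equation}
\label{inT}
z(t)\in T^+\qquad\text{for }\tau(H)\leq t\leq\tau(H').
\end{equation}

\paragraph{Handles.}
For $j=1,2$, choose a smooth map $\psi_j:S\to\R^2/\Z^2$ which vanishes outside $S_j$ and on the collar of $c_j$, and which induces the identification $H_1(S_j)=\Z^2$. A lift $\tilde\psi_j:\tS\to\R^2$ is constant on each wall. The {\em class} of a crossing of a tile over $S_j$ is $\tilde\psi_j(\partial H')-\tilde\psi_j(\partial H)\in\Z^2$. It is invariant under $\Gamma$.

\begin{lem}
\label{handle}
Let $j=1$ in model {\rm(B)}, or $j=1,2$ in model {\rm(C)}. Let $(H,H')$ be a crossing of a tile over $S_j$, with class $y\neq0$. For a path as above with $n=\lfloor\theta_j(\tau(H))\rfloor\geq0$,
\[
\tau(H')-\tau(H)\geq\lambda^n/C,
\]
where $C$ depends on $y$ but not on the path.
\end{lem}

\begin{proof}
By (\ref{inT}) and (L2), $\theta_j\in[n,n+\frac32]$ during the crossing. So along this part of the path, $\sigma_\theta$ is uniformly comparable to $(\varphi_j^n)^*\sigma$. Let $\omega$ be the projection of this part of $z(t)$ to $S$. Then the $\sigma$-length of $\varphi_j^n\circ\omega$ is at most $C(\tau(H')-\tau(H))$. The endpoints of $\omega$ lie in the collar of $c_j$, where $\varphi_j$ is the identity and $\psi_j=0$. Closing $\omega$ inside this collar, we see that $\psi_j\circ\varphi_j^n\circ\omega$ is a loop of class $A_j^ny$. Its length is at least $|A_j^ny|$, and $|A_j^ny|\geq\lambda^n/C$ because the eigendirections of $A_j$ are irrational.
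\end{proof}

\paragraph{Twisted collars.}
Let $\gamma_0\in\Gamma$ correspond to $c'$, oriented so as to cross $c_0$ towards increasing $r$. Its $\sigma$-axis enters successively half-planes $H_k=\gamma_0^kH_0$, $k\in\Z$, bounded by lifts of $c_0$, and $(H_k,H_{k+1})$ is a crossing of a tile $T_k$ over $S_0$. About $\partial H_k$ we use the Fermi coordinates obtained from those about $\partial H_0$ by applying $\gamma_0^k$.

\begin{lem}
\label{collar}
In model {\rm(A)} or {\rm(B)}, consider an admissible path with $z(0)\notin H_{k-1}^+$ and with target in $H_{k+1}(\infty)$. Set $t_i=\tau(H_i)$. There is $t_k'\in[t_k,t_{k+1}]$ such that $z(t)$ lies in the strip $|r|\leq\rho$ about $\partial H_k$ for $t\in[t_k,t_k']$, and
\[
t_{k+1}-t_k'\leq C,\qquad\bigl|s(t_k')-s(t_k)-\ell\,\theta(t_k)\bigr|\leq C .
\]
The constant does not depend on $k$ or on the path.
\end{lem}

\begin{proof}
On $[t_{k-1},t_k]$ we straighten the path in $T_{k-1}$, as (\ref{inT}) allows. Let $D(t)\geq\rho$ be the $\sigma$-distance from $\hat z(t)$ to $\partial H_k$, and let $\hat s(t)$ be the coordinate of the nearest point of $\partial H_k$. By Lemma \ref{walls} (i), $\hat z'$ is within $\Pi(\rho)+2\eta<\pi/2-\eta$ of the perpendicular. Hence
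\begin{equation}
\label{appr}
D'\leq-\tfrac12\sin\eta,\qquad|\hat s'|\leq2/\cosh D,
\end{equation}
and the total variation of $\hat s$ is bounded. The walls $\partial H_{k-1}$ and $\partial H_k$ have no common endpoint, so the collar of the first has a bounded projection on the second. Thus $\hat s(t_{k-1})$ is bounded, and by (\ref{iota}),
\begin{equation}
\label{entry}
|s(t_k)+\ell\,\theta(t_k)|=|\hat s(t_k)|\leq C .
\end{equation}

Let $t_k'$ be the first time after $t_k$ at which $r=\rho$. Until then $|r|\leq\rho$, by Lemma \ref{walls} (i). We now straighten in $T_k$, which does not move the points of this strip. Let $o$ be the point $r=s=0$ of $\partial H_k$; its distance from $H_{k+1}$ does not depend on $k$. If $|s(t_k')|$ were large, $z(t_k')$ would be far from $H_{k+1}$, and the set $H_{k+1}\cup\{o\}$ would be seen from it under an angle less than $\eta$. The direction to $o$ is within $\Pi(\rho)$ of $-\partial_r$, and $\xi(t_k')$ is within $\eta$ of a direction pointing to $H_{k+1}(\infty)$. So $z'(t_k')$ would be within $\Pi(\rho)+3\eta<\pi/2$ of $-\partial_r$. This cannot happen when $r$ first reaches $\rho$. Therefore $|s(t_k')|\leq C$, and with (\ref{entry}) we get the second estimate. Moreover, $z(t_k')$ is at bounded distance from $H_{k+1}$, and the first inequality in (\ref{appr}), applied in $T_k$, bounds $t_{k+1}-t_k'$.
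\end{proof}

\section{The modulus of continuity of the holonomies}

\paragraph{From holonomies to crossing times.}
Let $g\in\mathcal{U}$. We first show that regular holonomies force orbits to cross tiles reasonably fast.

\begin{lem}
\label{crit}
Let $\gamma\in\Gamma$, let $H_0$ be a half-plane which the oriented axis of $\gamma$ enters transversally, let $H\subset H_0$ be a half-plane, and let $\theta^*\in\R^m$. For large $k$ there are points $p_k$ in the fiber $\theta=\theta^*$, with base point outside $H_0^+$ and with $\beta(p_k)\in\gamma^kH(\infty)$, with the following property. Let $\tau_k$ be the time $\tau(\gamma^kH)$ for the orbit of $p_k$, and let $\mathcal{F}$ be $\W^c$ or $\W^{cs}$.
\begin{enumerate}
\item If all holonomy germs of $\mathcal{F}$ are H\"older, then $\log\tau_k\leq Ck$.
\item If, for some $n$, all holonomy germs of $\mathcal{F}$ have modulus $\mu_n$, then $\log^*\tau_k=o(k)$.
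\end{enumerate}
\end{lem}

\begin{proof}
Choose $H'$ deep in $H$ and two distinct points $b,b'\in H'(\infty)$. Put $b_k=\gamma^kb$ and $b_k'=\gamma^kb'$. Let $p$ be a point of the fiber $\theta^*$ tangent to the oriented axis of $\gamma$, and let $J$ be the horocycle arc of length $4$ centered at $p$. We take $p$ so far back that the base points of $J$ are outside $H_0^+$. In the coordinate $w(p,\cdot)$, the element $\gamma$ acts on $\Sinf$ as a linear contraction. So for large $k$ the arc $J$ contains points $p_k\in L(b_k)$ and $q_k\in L(b_k')$. The difference $\Delta=w(\cdot,b_k')-w(\cdot,b_k)$ is constant on $J$, where it tends to zero and satisfies $|\Delta|\geq e^{-Ck}$. By Lemma \ref{exit} (i) and (\ref{sep}),
\begin{equation}
\label{near}
d(p_k,q_k)\leq8\cdot2^{-\tau_k}.
\end{equation}

The center leaf of $p_k$ meets the fiber in a curve, which we follow from $p_k$ with velocity $X+a_1U+a_2V$. Along it $|w(\cdot,b_k)|\leq1$, and (\ref{ric}) gives
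\[
\Delta'=\bigl(1-a_2\,(w(\cdot,b_k)+w(\cdot,b_k'))\bigr)\Delta .
\]
As $|a_2|\leq\alpha\leq1/20$, the function $|\Delta|$ grows at least like $e^{t/2}$ while $|w(\cdot,b_k')|\leq2$. So after a length at most $C_1k$ we reach a point $y_k$ with $|w(y_k,b_k')|=2$, and there
\begin{equation}
\label{far}
\dist(y_k,L(b_k'))\geq1/K .
\end{equation}

Choose finitely many smooth discs in $M$ transverse to $\mathcal{F}$, and a compact subset of each, so that every point of $M$ is joined to the union $Q$ of these subsets by a leafwise path of length at most $1$. We may assume that one of the subsets contains the projection of $J$. Fix $R\geq1$. The leafwise paths of length at most $R+2$ with endpoints in $Q$ form a compact family, and nearby paths define germs of the same holonomy map. So there is $\delta>0$ such that all their holonomies are defined on the $\delta$-ball about the initial point and have there a common modulus of continuity. In case (i) this modulus is $Ct^a$, and in case (ii) it is $C\mu_n(t)$. After decreasing $a$ and $\delta$, we may take it to be $t^a$, respectively $\mu_{n+1}(t)$. By the uniform continuity of $\mathcal{F}$, we may also assume the following: if $d(x,x')<\delta$ in $\tM$, then every point at leafwise distance at most $1$ from $x$ is at distance less than $1/K$ from the leaf of $x'$.

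Cut the curve from $p_k$ to $y_k$ into at most $C_1k/R+1$ arcs of length at most $R$, and join their endpoints to lifts of $Q$ by leafwise paths of length at most $1$, the first of which is constant. Apply the resulting holonomies, one after the other, to the pair $(p_k,q_k)$. The leaf of $q_k$ lies in $L(b_k')$, so by (\ref{far}) the distance of the pair reaches $\delta$ after at most $C_1k/R+1$ steps. In case (i), each of these steps divides the logarithm of the inverse distance by at most $1/a$, and (\ref{near}) gives $\tau_k\leq C^k$. In case (ii), each step lowers $\log^*$ of the inverse distance by at most $n+1$, so
\[
\log^*\tau_k\leq(n+1)C_1k/R+C(R).
\]
Since $C_1$ does not depend on $R$, and $R$ is arbitrary, $\log^*\tau_k=o(k)$.
\end{proof}

We can now prove Theorem \ref{hol}. Partial hyperbolicity, coherence and plaque expansivity were established in section \ref{fol}. By Remark \ref{rev} it is enough to consider $\W^c$ and $\W^{cs}$, so we only have to contradict the estimates of Lemma \ref{crit}. We take all the coordinates of $\theta^*$ equal to a large integer $n_*$.

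\paragraph{Dimension four.}
Consider model (B), with $\gamma=\gamma_0$ and with the half-planes $H_k$ of Lemma \ref{collar}. Choose a crossing $(H^-,H)$ of a tile over $S_1$, with non-zero class and $H^-\subset H_0$. It exists because $T_0$ is adjacent to a tile over $S_1$, and $\pi_1(S_1)$ maps onto $\Z^2$.

Along the orbit of $p_k$, set $n_i=\lfloor\theta(t_i)\rfloor$, so that $n_i\geq n_*$ by (L1). Lemma \ref{collar} applies for $1\leq i<k$. On $[t_i,t_i']$ we have $|s'|\leq2$, so this interval has length at least $(\ell n_i-C)/2$. On it $\chi_1=0$, hence $\theta'\geq\eps/2$. Using (L1) again,
\[
n_{i+1}\geq n_i+\frac{\eps}{4}(\ell n_i-C)-1\geq\Bigl(1+\frac{\eps\ell}{8}\Bigr)n_i,
\]
provided that $n_*$ is large. After time $t_k$ the orbit makes the crossing $(\gamma^kH^-,\gamma^kH)$, and Lemma \ref{handle} gives $\tau_k\geq\lambda^{n_k}/C$. So $\log\tau_k$ grows at least exponentially in $k$. By Lemma \ref{crit} (i), the first part of Theorem \ref{hol} follows.

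\paragraph{Dimension five.}
Consider model (C), and choose $\gamma\in\Gamma$ whose images under $\psi_1$ and $\psi_2$ are both non-zero in $\Z^2$. Its closed geodesic lies in none of $S_0,S_1,S_2$, so its axis enters some half-plane $H_0$ transversally. Take $H=H_0$. The axis goes from $\gamma^iH_0$ to $\gamma^{i+1}H_0$ through finitely many crossings, whose classes do not depend on $i$. The classes of those over $S_j$ add up to the image of $\gamma$ under $\psi_j$. So for each $j=1,2$ one of them is non-zero.

Along the orbit of $p_k$, let $n_i\geq n_*$ be the smaller of $\lfloor\theta_1\rfloor$ and $\lfloor\theta_2\rfloor$ at time $\tau(\gamma^iH_0)$, and let $0\leq i<k$. By Lemma \ref{handle}, the chosen crossing over $S_1$ between $\gamma^iH_0$ and $\gamma^{i+1}H_0$ lasts at least $\lambda^{n_i}/C$. During it $\chi_2=0$, so $\theta_2'\geq\eps/2$. The same holds with the indices exchanged. By (L1), and since $\lambda>2$,
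\[
n_{i+1}\geq n_i+\frac{\eps\lambda^{n_i}}{2C}-1\geq2^{n_i},
\]
provided that $n_*$ is large. As $|\theta_j'|\leq2\eps$, we have $\tau_k\geq(n_k-n_*)/(2\eps)$, and therefore $\log^*\tau_k\geq k-C$. By Lemma \ref{crit} (ii), this completes the proof of Theorem \ref{hol}. \qed

\section{The modulus of continuity of the leaf conjugacy}

\paragraph{The return maps.}
Consider model (A), where $Z_\eps=X+\eps Y_1$. We apply section \ref{fol} to $g=\Phi^1_\eps$, whose interpolated orbits are the flow lines, and we write $L_\eps$, $N_\eps$, $\beta_\eps$. Let $P_\eps$ be the restriction of $\Phi_\eps^{1/\eps}$ to the fiber of $M$ over $0\in\R/\Z$. It is a diffeomorphism of the unit tangent bundle of $(S,\sigma)$, and it depends smoothly on $\eps$.

The flow commutes with $g$, so it preserves the splitting of $g$. It also preserves each $L_\eps(b)$. Since $d\theta$ is invariant, $E^s$ and $E^u$ are tangent to the fibers. Hence $P_\eps$ is partially hyperbolic, with center $E^c\cap\ker d\theta$, and the intersections of $\W^{cs}$ and $\W^{cu}$ with the fiber make it dynamically coherent. A pseudo-orbit of $P_\eps$ with small jumps is interpolated by an admissible path, at the times $n/\eps$. So the last paragraph of the proof of Proposition \ref{leaves} shows that $P_\eps$ is plaque expansive.

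\begin{lem}
\label{curves}
Every complete curve $\omega$ in a fiber of $\tM$ which is tangent to $E^c$ lies in some $L_\eps(b)$. The point $b$ is the only one for which $|\angle(\cdot,b)|\leq\pi/2$ on $\omega$.
\end{lem}

\begin{proof}
Suitably parametrized, $\omega$ is a slow path defined on $\R$, with constant $\theta$. By Lemma \ref{bounded} and (\ref{dich}) there is exactly one $b$ with $|\angle(\cdot,b)|\leq\pi/2$ on $\omega$, and in fact $|\angle(\cdot,b)|<\eta$ on $\omega$. Then $g(\omega)$ is a curve of the same kind, and $|w(\cdot,b)|\leq1$ on it. By induction this holds on every $g^n(\omega)$, so $\omega\subset L_\eps(b)$.
\end{proof}

By this lemma and Remark \ref{rev}, every complete curve tangent to the center of $P_\eps$ is a center leaf. So the center foliation of $P_\eps$ is unique.

\paragraph{Proof of Theorem \ref{conj}.}
Let $H_k$ be as in Lemma \ref{collar}, let $b$ be the attracting fixed point of $\gamma_0$, and let $b_k$ be an endpoint of $\partial H_k$. We claim that for every $p\in L_\eps(b)$ with $\theta(p)=0$ there is a constant $C$ such that, for large $k$,
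\begin{equation}
\label{rate}
C^{-1}(1+\eps\ell)^k\leq N_\eps(p,b_k)\leq C(1+\eps\ell)^k .
\end{equation}
Along the flow line of $p$ we have $\theta(t)=\eps t$, and Lemma \ref{collar} applies for all large $k$. In the strip $|r|\leq\rho$ all the metrics $\sigma_\theta$ agree with $\sigma$, so on $[t_k,t_k']$ the curve $z(t)$ is a unit speed $\sigma$-geodesic. Its length differs from $|s(t_k')-s(t_k)|$ by at most $2\rho$. Therefore
\[
t_{k+1}=(1+\eps\ell)\,t_k+O(1).
\]
It follows that $t_k=a(1+\eps\ell)^k+O(1)$ for some $a\geq0$. Each strip takes time at least $2\rho$ to cross, so $t_k\to\infty$ and $a>0$. By Lemma \ref{exit},
\[
t_{k-k_0-1}\leq N_\eps(p,b_k)\leq t_{k+k_0+1}+1
\]
for large $k$, and (\ref{rate}) follows.

Let $r_0$ be smaller than $1/K$ and than the injectivity radius of the fiber, and let $\eps'<\eps$ and $h$ be as in the theorem. Lift $h$ to a map of the fiber $\theta=0$ of $\tM$ which moves points by at most $r_0$. If a center leaf lies in $L_\eps(b')$, then $|\angle(\cdot,b')|\leq\eta+Kr_0<\pi/2$ on its image. By Lemma \ref{curves} the image lies in $L_{\eps'}(b')$. Thus $\beta_{\eps'}\circ h=\beta_\eps$.

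Take $p$ as above, and let $q_k$ be the point of $L_\eps(b_k)$ on its horocycle. Then $h(p)\in L_{\eps'}(b)$ and $h(q_k)\in L_{\eps'}(b_k)$. Applying (\ref{sep}) and (\ref{rate}) with both parameters, we find for large $k$
\[
\log\frac{1}{d(p,q_k)}\geq C^{-1}(1+\eps\ell)^k,\qquad
\log\frac{1}{d(h(p),h(q_k))}\leq C(1+\eps'\ell)^k .
\]
The quotient of the second quantity by the first tends to zero, so $h$ satisfies no H\"older condition at $p$.

Finally, $\beta_\eps$ is continuous and injective on horocycles, and the orbit $\Gamma b$ is dense in $\Sinf$. So every horocycle arc contains a $\Gamma$-translate of such a point $p$, and $h$ is H\"older on no open set. \qed

\end{document}
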